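\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hd}{\mathcal H_d(S)}
\newcommand{\bG}{\partial_\infty\Gamma}
\newcommand{\La}{L_{\alpha_k}}
\newcommand{\pair}[2]{\langle #1\mid #2\rangle}
\newcommand{\uP}{\underline P}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Hom}{Hom}

\title{Uniform counting for simple root flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge2$ and let $\Gamma=\pi_1(S)$. A representation of $\Gamma$ into $\mathsf{PSL}_d(\R)$ is \emph{Hitchin} if it can be deformed to a $d$-Fuchsian one, that is, to a Fuchsian representation followed by the irreducible representation of $\mathsf{PSL}_2(\R)$. The conjugacy classes of Hitchin representations form the Hitchin component $\Hd$, see \cite{hitchin}. By work of Labourie \cite{labourie}, if $\rho\in\Hd$ and $\gamma\ne1$, then the eigenvalues of $\rho(\gamma)$ have distinct moduli $\lambda_1>\cdots>\lambda_d$. The \emph{simple root lengths}
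$$\La(\rho(\gamma))=\log\frac{\lambda_k(\rho(\gamma))}{\lambda_{k+1}(\rho(\gamma))},\qquad 1\le k\le d-1,$$
are the periods of the \emph{simple root flows} studied by Bridgeman, Canary, Labourie and Sambarino \cite{BCLS}. Potrie and Sambarino \cite{PS} proved that these flows have entropy one. They are therefore natural analogues of the geodesic flow of a hyperbolic surface.

For hyperbolic surfaces, the value of the entropy is accompanied by estimates which hold on the whole of moduli space. There are at most $3g-3$ short primitive geodesics, and the number of primitive geodesics of length at most $T$ is bounded by a universal multiple of $(g-1)e^T$, see Buser \cite[Lemma 6.6.4]{buser}. Such estimates are the basic tools for controlling degenerations.

In this paper, we show that simple root flows obey estimates of this kind on the whole Hitchin component. Let $\mathcal P$ be the set of primitive conjugacy classes in $\Gamma$ and let
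$$N_k(\rho,T)=\#\{[\gamma]\in\mathcal P\mid \La(\rho(\gamma))\le T\}.$$

\begin{theorem}\label{main}
If $\rho\in\Hd$ and $T\ge0$, then
$$\sum_{k=1}^{d-1}N_k(\rho,T)\le 1200\,d^3\,|\chi(S)|\,e^T.$$
Moreover, there are constants $c,T_0>0$, depending only on $d$ and $g$, such that
$$N_k(\rho,T)\ge c\,\frac{e^T}{T}$$
for every $\rho\in\Hd$, every $k$ and every $T\ge T_0$.
\end{theorem}

For a fixed representation, finer asymptotics are available (Sambarino \cite{sambarino}, Chow--Sarkar \cite{CS}), and the entropy theorem has been extended to other positive representations (see Yao \cite{yao}). These results give no control as $\rho$ degenerates, and when $d\ge3$ there are many ways to degenerate. Even the thick part of the quotient of $\Hd$ by the mapping class group has infinite symplectic volume \cite{AKKLJ}. Zhang \cite{zhang} found large families of sequences along which the entropy of the Hilbert length $\log(\lambda_1/\lambda_d)$ tends to zero. Theorem \ref{main} says that the unmarked simple root spectra change very little along any sequence at all.

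Our second result is a Margulis lemma for simple roots.

\begin{theorem}\label{margulis}
If $\rho\in\Hd$, then all but at most $80\,d^3|\chi(S)|$ classes $[\gamma]\in\mathcal P$ satisfy
$$\frac{\lambda_k(\rho(\gamma))}{\lambda_{k+1}(\rho(\gamma))}>\frac32\qquad\text{for every }k.$$
\end{theorem}

When $d=2$, the reason is that short curves are simple and disjoint. This reason disappears in higher rank. The collar lemmas of Lee--Zhang \cite{LZ}, Beyrer--Pozzetti \cite{BP} and Beyrer--Guichard--Labourie--Pozzetti--Wienhard \cite{BGLPW} compare a root length of one curve with a \emph{weight} length of a curve crossing it, and weight lengths can be arbitrarily large. Curves with small root length may cross (see \cite[Section 7]{BP}), and they may even fill the surface (see Section \ref{example}).

The two bounds in Theorem \ref{main} differ by a factor of $T$. We do not know whether the upper bound can be improved to a multiple of $e^T/T$ at every $T$. However, $e^T/T$ is the correct order on average.

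\begin{theorem}\label{mertens}
If $\rho\in\Hd$, $1\le k\le d-1$ and $T\ge T_0$, then
$$c\log\frac{T}{T_0}\ \le\sum_{\substack{[\gamma]\in\mathcal P\\ \La(\rho(\gamma))\le T}}e^{-\La(\rho(\gamma))}\ \le\ 800\,d^3|\chi(S)|\log(e+7T).$$
\end{theorem}

It follows that the simple root spectra form a precompact family, and that no entropy is lost in the limit. Let $\ell_1^k(\rho)\le\ell_2^k(\rho)\le\cdots$ list the $\La$-lengths of the classes in $\mathcal P$, with multiplicity.

\begin{corollary}\label{compact}
There is a constant $A$, depending only on $d$ and $g$, such that
$$\log n-A\le\ell_n^k(\rho)\le\log n+\log\log(n+2)+A$$
for all $\rho\in\Hd$ and all $k$ and $n$. In particular, every sequence in $\Hd$ has a subsequence along which all the numbers $\ell_n^k$ converge, and each limiting list has exponential growth rate one.
\end{corollary}

We also obtain a uniform version of the entropy inequalities of \cite{PS}.

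\begin{corollary}\label{other}
Let $L=\sum a_k\La$, where $a_k\ge0$ and $a=\sum a_k>0$. If $\rho\in\Hd$, then at most $1200\,d^3|\chi(S)|e^{T/a}$ classes in $\mathcal P$ satisfy $L(\rho(\gamma))\le T$.
\end{corollary}

The exponent $1/a$ is attained on the Fuchsian locus. Pinching a pants decomposition shows that the linear dependence on $\chi(S)$ in the upper bounds is optimal. We make no such claim for the factor $d^3$.

The proofs use the Liouville currents of $\rho$. The one for $k=1$ is the subject of \cite{BCLS}, and there is one for each $k$, see Martone--Zhang \cite{MZ}. We cut $S$ into ideal triangles. A Liouville-random geodesic with given backward endpoint $x$ turns left or right in each triangle, with probabilities which depend on $x$. For a closed geodesic, the product of these probabilities over one period is $e^{-\La}$. The main observation is that \emph{the probabilities, as functions of $x$, have total variation bounded in terms of $d$ and $g$ alone}. Indeed, they can increase only as fast as the Liouville current allows. So their variation is controlled by the volume of the flow, which we bound by an integration by parts. The counting theorems are then deduced from the variation bound. A closed geodesic of bounded root length may cross arbitrarily many triangles, so none of the estimates may depend on the number of triangles crossed.

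Several ingredients have precedents. Ratios like our probabilities occur in the McShane identities of Huang and Sun \cite{HS}. The one-sided inequality of Lemma \ref{variation} is related to the comparisons of cross ratios in \cite{BP,BGLPW}. The integration by parts is the one behind the symmetry of Arnold's asymptotic linking number \cite{arnold}, and the splitting of Liouville volume among ideal triangles appears for $d=2$ in Bridgeman--Dumas \cite{BD}. The use of bounded variation to control periodic orbits is familiar for interval maps (Baladi--Keller \cite{BK}). Proposition \ref{unmarked} is modelled on the count of periodic orbits of piecewise contractions (Nogueira--Pires \cite{NP}).

\section{Simple root flows and their Liouville currents}

In Section \ref{recall} we collect the facts about Hitchin representations that we will use. In Section \ref{currents} we write down the density of the Liouville currents and describe the flows in terms of their conditional measures.

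\subsection{Limit curves and flows}\label{recall}

Fix a hyperbolic metric on $S$. We identify $\bG$ with $\partial_\infty\mathbb H^2$, and a pair $(x,y)$ in $\mathcal G(S)=\bG^2\setminus\Delta$ with the geodesic from $x$ to $y$. The repelling and attracting fixed points of $\gamma\ne1$ are $\gamma_-$ and $\gamma_+$.

\begin{theorem}[{Labourie \cite{labourie}, Pozzetti--Sambarino--Wienhard \cite[Prop. 8.11]{PSW}}]\label{curves}
If $\rho\in\Hd$, there is a continuous equivariant map $(\xi^1,\ldots,\xi^{d-1})$ from $\bG$ to the space of complete flags, depending continuously on $\rho$, with the following properties.
\begin{enumerate}
\item If $x\ne y$, then $\xi^{d-j}(x)\oplus\xi^j(y)=\R^d$. The space $\xi^j(\gamma_+)$ is the sum of the first $j$ eigenlines of $\rho(\gamma)$.
\item The map $\xi^j$ is a homeomorphism onto a $C^1$ circle in the Grassmannian. Its tangent line at $\xi^j(x)$ is $\Hom(\xi^j(x)/\xi^{j-1}(x),\xi^{j+1}(x)/\xi^j(x))$.
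\end{enumerate}
\end{theorem}

A \emph{geodesic current} is a locally finite $\Gamma$-invariant measure $\mu$ on $\mathcal G(S)$. It defines a measure $\mu\otimes d\tau$ on the unit tangent bundle $\mathsf U(S)$, where $\tau$ is the time along the geodesic flow. If a continuous function $f$ on $\mathsf U(S)$ has periods $L(\gamma)$, we set
$$\pair\mu L=\int_{\mathsf U(S)}f\ d\mu\otimes d\tau.$$
Since weighted closed geodesics are dense among currents \cite{sigmund}, this depends only on $L$, and it is linear in $L$. We write $\La^\rho(\gamma)=\La(\rho(\gamma))$.

The simple root flow $\mathsf L^{\alpha_k}_\rho$ is a principal $\R$-bundle over $\mathcal G(S)$. Its fiber over $(x,y)$ consists of the non-zero tangent vectors to the curve $\xi^{d-k}$ at $x$, up to sign, and $\tau\in\R$ acts by the scaling $\phi_\tau(v)=e^\tau v$. We use two facts from \cite[Sections 2.4 and 3.3, Prop. 6.1]{BCLS}.
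\begin{itemize}
\item[(F1)] The group $\Gamma$ acts properly and cocompactly on $\mathsf L_\rho^{\alpha_k}$. For any current $\mu$, the quotient has volume $\pair\mu{\La^\rho}$ with respect to $\mu\otimes d\tau$.
\item[(F2)] Locally in $\Hd$, the function $\La^\rho$ is given by the periods of a H\"older function on $\mathsf U(S)$ which depends analytically on $\rho$.
\end{itemize}

\subsection{Liouville currents}\label{currents}

Choose orthonormal covectors $\varphi_1,\ldots,\varphi_d$ such that $\varphi_1,\ldots,\varphi_j$ vanish on $\xi^{d-j}(x)$, for each $j$. Choose orthonormal vectors $v_1,\ldots,v_d$ such that $v_1,\ldots,v_j$ span $\xi^j(y)$, for each $j$. Set
$$\Delta_j(x,y)=\big|\det(\varphi_a(v_b))_{a,b\le j}\big|.$$
These functions are continuous and positive on $\mathcal G(S)$, and $\Delta_0=\Delta_d=1$. Let $\sigma_j$ be the arc length measure of the curve $\xi^j$, regarded as a measure on $\bG$. For $1\le k\le d-1$ we define
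$$K_k=\frac{\Delta_{k-1}\Delta_{k+1}}{\Delta_k^2}\qquad\text{and}\qquad\omega_k=K_k(x,y)\,\sigma_{d-k}(dx)\,\sigma_k(dy),$$
and we set $\omega_0=\omega_d=0$.

\begin{lemma}\label{crossratio}
If the distinct points $x,x',y,y'$ occur in this order around the circle, in either direction, then
$$\omega_k([x,x']\times[y,y'])=\log\frac{\Delta_k(x,y)\,\Delta_k(x',y')}{\Delta_k(x,y')\,\Delta_k(x',y)}.$$
In particular, $\omega_k$ is a geodesic current which depends continuously on $\rho$.
\end{lemma}

\begin{proof}
By Theorem \ref{curves}, the derivative of $v_1\wedge\cdots\wedge v_k$ with respect to $\sigma_k$ is $\pm v_1\wedge\cdots\wedge v_{k-1}\wedge v_{k+1}$. The same formula holds for the covectors, with $\sigma_{d-k}$. The Desnanot--Jacobi identity for minors then gives
$$\partial_x\partial_y\log\Delta_k=\pm K_k.$$
The sign is constant, as $\mathcal G(S)$ is connected and $K_k>0$. Integrating gives the formula up to sign. The sign is correct because the right hand side tends to $+\infty$ when $x'\to y$. Finally, the right hand side is a projective invariant of the four flags.
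\end{proof}

We call $\omega_k$ the $k^{\rm th}$ \emph{Liouville current}. Up to normalization, $\omega_1$ is the current of \cite{BCLS}.

Until further notice we fix $\rho$ and $k$ and write $\omega=\omega_k$. The conditional measure of $\omega$ on the geodesics leaving $x$ is
$$\nu_x=K_k(x,y)\,\sigma_k(dy).$$
It is locally finite on $\bG\setminus\{x\}$, has full support and has no atoms. The invariance of $\omega$ gives $\gamma_*\nu_x=|\gamma'(x)|\,\nu_{\gamma x}$, where $\gamma'$ is the derivative along the curve $\xi^{d-k}$. Hence ratios of $\nu_x$-masses are $\Gamma$-invariant. The map $v\mapsto|v|\nu_x$ identifies $\mathsf L_\rho^{\alpha_k}$ equivariantly with the set of triples $(x,y,\nu)$, where $\nu$ is a positive multiple of $\nu_x$. Since $|\gamma'(\gamma_-)|=\lambda_k/\lambda_{k+1}$, every Borel set $J$ satisfies
\begin{equation}\label{period}
\nu_{\gamma_-}(\gamma J)=e^{-\La(\rho(\gamma))}\,\nu_{\gamma_-}(J).
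\end{equation}

\begin{lemma}\label{collide}
Let $b\neq b'$, and suppose that $x_n\ne a_n$ converge to a common limit which lies outside the arc $[b,b']$. Then $\nu_{x_n}([b,b'])/\nu_{x_n}([a_n,b])\to0$, where $[a_n,b]$ is the arc which avoids $x_n$.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts cocompactly on triples of distinct points. After passing to a subsequence, we can choose $\gamma_n$ so that $\gamma_n(x_n,a_n,b)$ converges to such a triple. The hyperbolic cross ratio shows that $\gamma_n[b,b']$ shrinks to the point $\lim\gamma_nb$. The ratio is invariant, $K_k$ is continuous and $\sigma_k$ has no atoms, so the ratio tends to zero.
\end{proof}

\section{Crossing ideal triangles}

In Section \ref{steps} we define the transition probabilities, and in Section \ref{volume} we express the volume of the flow in terms of them. In Section \ref{BV} we bound their variation by this volume.

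\subsection{Steps and their probabilities}\label{steps}

Choose a simple closed geodesic $\delta$ on $S$. Complete it to a geodesic lamination by adding finitely many leaves which spiral onto $\delta$ and cut $S$ into $2|\chi(S)|$ ideal triangles. We lift this picture to $\mathbb H^2$. A lift of $\delta$ is a limit of leaves from both sides, and every other leaf is the common side of two triangles. A \emph{vertex} is an endpoint of a leaf. There are countably many vertices, and each is fixed by a conjugate of $\delta$.

A \emph{step} $s$ is a triangle together with two of its sides, called the \emph{entrance} and the \emph{exit}. Their common vertex is the \emph{pivot}. Let $I_s$ be the open arc of $\bG$ which the entrance cuts off from the triangle, and let $\hat J_s$ be its complement. Let $J_s\subset\hat J_s$ be the closed arc which the exit cuts off. The geodesic $(x,y)$ \emph{takes} the step $s$ if $x\in I_s$ and $y$ is interior to $J_s$. The group $\Gamma$ acts freely on the set of steps, with $12|\chi(S)|$ orbits. We write $\sum_{s/\Gamma}$ for a sum over representatives.

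We write $s<t$ if $\hat J_t\subset J_s$. In that case $I_s\subset I_t$. The steps taken by a geodesic are totally ordered. This has two consequences which we use constantly.
\begin{itemize}
\item Two steps $t,t'\ge s$ are comparable unless $J_t$ and $J_{t'}$ have disjoint interiors.
\item For given $t$ and $x$, the steps $s\le t$ with $x\in I_s$ are totally ordered.
\end{itemize}
An \emph{antichain after $s$} is a set of pairwise incomparable steps $t\geq s$.

For $x\in I_s$ and $t\ge s$, we define
$$p_s(x)=\frac{\nu_x(J_s)}{\nu_x(\hat J_s)}\qquad\text{and}\qquad P_x(s,t)=\frac{\nu_x(J_t)}{\nu_x(J_s)}.$$
These are continuous in $x$ and $\Gamma$-invariant. The two steps with a given triangle and entrance have probabilities adding up to $1$. If $\mathcal F$ is an antichain after $s$, then
\begin{equation}\label{antichain}
\sum_{t\in\mathcal F}P_x(s,t)\le1.
\end{equation}
By Lemma \ref{collide}, $p_s(x)$ tends to $1$ as $x$ tends to the pivot, and tends to $0$ at the other end of $I_s$. If $s<\gamma s$ and $\gamma_-\in I_s$, then \eqref{period} gives
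\begin{equation}\label{closed}
P_{\gamma_-}(s,\gamma s)=e^{-\La(\rho(\gamma))}.
\end{equation}

There may be infinitely many steps between two given ones, since a geodesic may cross $\delta$. This causes no difficulty.

\begin{lemma}\label{product}
\begin{enumerate}
\item If $s<s'$, then $\log P_x(s,s')=\sum_{s<t\le s'}\log p_t(x)$, uniformly on compact subsets of $I_s$.
\item If $x\ne y$ are not vertices, then the intervals $[\nu_x(J_s),\nu_x(\hat J_s))$, for the steps $s$ taken by $(x,y)$, partition $(0,\infty)$ up to a countable set.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $y$ is not a vertex. The geodesic $(x,y)$ meets the lamination in a countable closed set. To each leaf that it crosses, assign the $\nu_x$-mass of the arc containing $y$ which is cut off by the leaf. This function is continuous and strictly decreasing. So, between any two of its values, it takes a countable closed set of values, whose gaps are the intervals $(\nu_x(J_s),\nu_x(\hat J_s))$. Taking logarithms gives (1), and the convergence is locally uniform by Dini's theorem.

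The arcs shrink to $y$, since otherwise the leaves would accumulate on a leaf ending at $y$. So their masses tend to $0$. If $x$ is not a vertex, then in the backward direction the complementary arcs shrink to $x$, and the masses tend to $\infty$ by Lemma \ref{collide}. This gives (2).
\end{proof}

\subsection{The volume of the flow}\label{volume}

To a step $s$ we associate the box
$$B_s=\{(x,y,\nu)\in\mathsf L_\rho^{\alpha_k}\mid x\in I_s,\ y\in \operatorname{int}J_s,\ \nu(J_s)\le1<\nu(\hat J_s)\}.$$
The flow crosses $B_s$ in time $-\log p_s(x)$. Let $\mu$ be a current which gives no mass to the geodesics with an endpoint at a vertex; every Liouville current has this property. By Lemma \ref{product}, the boxes partition $\mathsf L_\rho^{\alpha_k}$ up to a null set. So (F1) gives
\begin{equation}\label{volformula}
\pair\mu{\La^\rho}=\sum_{s/\Gamma}\int_{I_s\times J_s}-\log p_s(x)\,d\mu(x,y).
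\end{equation}
Let $h_s$ be the measure on $I_s$ given by $h_s(X)=\omega(X\times\hat J_s)$. Then $\omega(X\times J_s)=\int_Xp_s\,dh_s$, so the volume of the flow with respect to its own Liouville current is
\begin{equation}\label{mk}
m_k(\rho):=\pair{\omega_k}{\La^\rho}=\sum_{s/\Gamma}\int_{I_s}-p_s\log p_s\,dh_s.
\end{equation}

\subsection{Bounded variation}\label{BV}

Let $V=\sum_{s/\Gamma}\Var(p_s)$, where $\Var$ denotes the total variation on $I_s$.

\begin{lemma}\label{variation}
Orient $I_s$ towards the pivot. Then $p_s$ has locally bounded variation, and
$$dp_s\le2\,p_s(1-p_s)\,dh_s$$
as measures. Consequently, $V\le4m_k(\rho)-12|\chi(S)|$.
\end{lemma}

\begin{proof}
Let $x,x'\in I_s$, with $x'$ closer to the pivot. If $y\in J_s$ and $y'\in\hat J_s\setminus J_s$, then $x,x',y,y'$ occur in this order. Let $Q=[x,x']\times[y,y']$. Lemma \ref{crossratio}, applied to $k-1$, $k$ and $k+1$, gives
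$$\log\frac{K_k(x',y)K_k(x,y')}{K_k(x,y)K_k(x',y')}=2\omega_k(Q)-\omega_{k-1}(Q)-\omega_{k+1}(Q)\le2h_s([x,x']).$$
We exponentiate, clear denominators and integrate over $y$ and $y'$ to obtain
$$\log\frac{p_s(x')}{1-p_s(x')}-\log\frac{p_s(x)}{1-p_s(x)}\le2h_s([x,x']).$$
The first claim follows from the chain rule for continuous functions of bounded variation.

Since $1-p\le-\log p$, the positive variation of $p_s$ is at most $2\int-p_s\log p_s\,dh_s$. The net increase of $p_s$ is $1$, so $\Var(p_s)\le4\int-p_s\log p_s\,dh_s-1$. We now sum over $s$ and use \eqref{mk}.
\end{proof}

\begin{lemma}\label{leibniz}
If $s<s'$, then $x\mapsto P_x(s,s')$ has locally bounded variation on $I_s$, and
$$|dP(s,s')|\le\sum_{s<t\le s'}\frac{P(s,t)}{p_t}\,P(t,s')\,|dp_t|.$$
\end{lemma}

\begin{proof}
By Lemma \ref{variation}, $d\log p_t\le2(1-p_t)\,dh_t$ in the direction of the pivot of $t$. So the variation of $\log p_t$ on a compact arc $[x,x']\subset I_s$ is at most
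$$4\,\omega\big([x,x']\times(\hat J_t\setminus J_t)\big)+|\log p_t(x)|+|\log p_t(x')|.$$
These bounds are summable over $s<t\le s'$, because the arcs $\hat J_t\setminus J_t$ are disjoint subsets of $J_s$. We may therefore differentiate the series of Lemma \ref{product} term by term.
\end{proof}

\section{The volume bound}

In this section we let $\rho$ and $k$ vary, and show that $m_k(\rho)$ is bounded on $\Hd$. We write $\omega_k^\rho$ for the Liouville currents of $\rho$, and we set $L_j^\rho(\gamma)=\log(\lambda_1\cdots\lambda_j)(\rho(\gamma))$. Then $\La^\rho=2L_k^\rho-L_{k-1}^\rho-L_{k+1}^\rho$, with $L_0^\rho=L_d^\rho=0$.

\begin{lemma}\label{symmetry}
If $\rho,\eta\in\Hd$, then $\pair{\omega_k^\eta}{L_j^\rho}=\pair{\omega_j^\rho}{L_k^\eta}$ for all $j$ and $k$.
\end{lemma}

\begin{proof}
Choose a smooth $\rho$-equivariant family of Euclidean norms $\|\cdot\|_z$ on $\Lambda^j\R^d$, indexed by $z\in\mathbb H^2$. Represent a transverse pair of subspaces of dimensions $d-j$ and $j$ by decomposable vectors $\mathbf a$ and $\mathbf b$. The form
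$$\theta=\frac{\mathbf a\wedge d\mathbf b}{\mathbf a\wedge\mathbf b}-d\log\|\mathbf b\|_z$$
is unchanged when $\mathbf a$ and $\mathbf b$ are rescaled. So it is a smooth $\Gamma$-invariant $1$-form on the product of $\mathbb H^2$ with the space of such pairs. Define $\theta'$ in the same way from $\eta$ and $k$. Both forms descend to the smooth manifold
$$E=\big(\mathbb H^2\times\{\text{pairs for }j\}\times\{\text{pairs for }k\}\big)/\Gamma.$$

We map $\mathsf U(S)$ to $E$ by sending the unit vector at $z$ on the geodesic $(x,y)$ to
$$\big(z,\ \xi_\rho^{d-j}(x),\ \xi_\rho^j(y),\ \xi_\eta^{d-k}(x),\ \xi_\eta^k(y)\big).$$
Parametrize $\bG$ by the sum of the visual measure and the arc length measures of these four curves. In this parameter the four curves and the map to $\partial_\infty\mathbb H^2$ are Lipschitz, and $\Gamma$ acts by bi-Lipschitz maps. So the coordinates $(x,y,\tau)$ make $\mathsf U(S)$ a closed oriented Lipschitz manifold, on which the map to $E$ is Lipschitz. Stokes' theorem, applied to $\theta\wedge\theta'$, gives
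$$\int_{\mathsf U(S)}\theta\wedge d\theta'=\int_{\mathsf U(S)}\theta'\wedge d\theta.$$

By Lemma \ref{crossratio}, the pullback of $d\theta'$ is the multiple of $dx\wedge dy$ given by the density of $\omega_k^\eta$. Along a geodesic, $\theta$ restricts to $-d\log\|\mathbf b\|_z$. The integral of this over a period of $\gamma$ is
$$\log\|\mathbf b\|_z-\log\|\rho(\gamma)^{-1}\mathbf b\|_z=L_j^\rho(\gamma).$$
So the left hand side is $\pair{\omega_k^\eta}{L_j^\rho}$. Similarly, the right hand side is $\pair{\omega_j^\rho}{L_k^\eta}$.
\end{proof}

\begin{proposition}\label{total}
If $\rho\in\Hd$, then $\sum_km_k(\rho)=M$, where $M=\frac{\pi^2}{3}\,d(d^2-1)\,|\chi(S)|$.
\end{proposition}

\begin{proof}
Let $F(\rho,\eta)=\sum_k\pair{\omega_k^\rho}{\La^\eta}$. By Lemma \ref{symmetry} and the symmetry of the Cartan matrix, $F(\rho,\eta)=F(\eta,\rho)$.

We evaluate $\pair{\omega_k^\rho}{\La^\eta}$ using \eqref{volformula} for $\eta$. Grouping the two steps with a common triangle and entrance, we obtain integrals against $h_s$ of
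$$-p\log q-(1-p)\log(1-q),$$
where $p$ and $q$ are the probabilities for $\rho$ and $\eta$. This expression is smallest when $q=p$. So $F(\rho,\cdot)$ has a minimum at $\rho$. By (F2) and the continuity of $\omega_k^\rho$, the function $F(\rho,\cdot)$ is smooth, with second derivatives bounded locally uniformly in $\rho$. Along a smooth path $\{\rho_a\}$ we therefore have
$$F(\rho_a,\rho_b)-F(\rho_a,\rho_a)=O(|a-b|^2).$$
By symmetry, $F(\rho_a,\rho_a)-F(\rho_b,\rho_b)=O(|a-b|^2)$. Hence $F(\rho,\rho)=\sum_km_k(\rho)$ is constant on $\Hd$.

At a $d$-Fuchsian representation, $\omega_k=k(d-k)\,dx\,dy/(x-y)^2$, so that $dh_s=k(d-k)\,dp_s/(p_s(1-p_s))$. Each of the $12|\chi(S)|$ terms in \eqref{mk} then equals
$$k(d-k)\int_0^1\frac{-\log p}{1-p}\,dp=k(d-k)\frac{\pi^2}{6}.$$
Since $\sum_kk(d-k)=d(d^2-1)/6$, the constant is $M$.
\end{proof}

\section{The upper bounds}

We fix $\rho$ and $k$ again. In Section \ref{marks} we single out the steps which are not too likely and prove the basic estimate. In Section \ref{unmarkedsec} we count the closed geodesics which avoid such steps, and in Section \ref{markedsec} we count the others.

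\subsection{Marked steps}\label{marks}

For $u\in(0,1)$, let $\mathcal B_u$ be the set of $\Gamma$-orbits of pairs $(s,x)$ with $p_s(x)=u$. Banach's indicatrix formula gives $\int_0^1\#\mathcal B_u\,du=V$. So we can fix $u\in(\frac12,\frac23)$ such that $\mathcal B=\mathcal B_u$ satisfies
$$\#\mathcal B\le6V,$$
and such that $u$ is none of the countably many values $p_s(\gamma_-)$.

We say that $s$ is \emph{marked at} $x$ if $x\in I_s$ and $p_s(x)\le u$. By Lemma \ref{product}, only finitely many steps between $s$ and $s'$ are marked somewhere on a given compact subset of $I_s$.

\begin{lemma}\label{sums}
Let $x\in I_t$.
\begin{enumerate}
\item The sum of $P_x(s,t)$, over the steps $s<t$ marked at $x$, is at most $3p_t(x)$.
\item For $r>0$, the steps $s>t$ marked at $x$ with $r\le P_x(t,s)<\frac32r$ form an antichain.
\item At most $3/r$ steps $s>t$ are marked at $x$ and satisfy $P_x(t,s)\ge r$.
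\end{enumerate}
\end{lemma}

\begin{proof}
The steps in (1) can be listed as $s_1>s_2>\cdots$, and $P_x(s_j,t)\le(\frac23)^{j-1}p_t(x)$. This gives (1). If $t<s<s'$ and $s'$ is marked at $x$, then $P_x(t,s')\le\frac23P_x(t,s)$, which gives (2). By \eqref{antichain}, the antichain in (2) has at most $1/r$ elements. Summing over $r,\frac32r,\frac94r,\ldots$ gives (3).
\end{proof}

The following estimate drives all the counting arguments.

\begin{proposition}\label{key}
Suppose that, whenever $s$ is marked at $x$, we are given an antichain $\mathcal F(s,x)$ of steps $s'>s$, depending measurably and equivariantly on $(s,x)$. Set $\mathcal F(s,x)=\emptyset$ if $s$ is not marked at $x$. Then
$$\sum_{(s,s')/\Gamma}\ \int_{\{x\,\mid\,s'\in\mathcal F(s,x)\}}|dP(s,s')|\le3V.$$
\end{proposition}

\begin{proof}
Lemma \ref{leibniz} bounds the left hand side by a sum over the orbits of triples $s<t\le s'$. We choose representatives by fixing $t$, and obtain the bound
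$$\sum_{t/\Gamma}\int_{I_t}\ \sum_{\substack{s<t\\ \text{marked at }x}}\frac{P_x(s,t)}{p_t(x)}\sum_{\substack{s'\in\mathcal F(s,x)\\ s'\ge t}}P_x(t,s')\ |dp_t|(x).$$
The innermost sum is at most $1$ by \eqref{antichain}. The sum over $s$ is then at most $3$ by Lemma \ref{sums}.
\end{proof}

\subsection{Closed geodesics without marked steps}\label{unmarkedsec}

Let $[\gamma]\in\mathcal P$ be different from $[\delta^{\pm1}]$. Then $\gamma_\pm$ are not vertices. Let $n(\gamma)$ be the number of steps, modulo $\langle\gamma\rangle$, which are taken by the axis of $\gamma$ and marked at $\gamma_-$. By \eqref{closed} and Lemma \ref{product},
\begin{equation}\label{cost}
\La(\rho(\gamma))\ge n(\gamma)\log(1/u),\qquad\text{where }1/u>3/2.
\end{equation}

\begin{proposition}\label{unmarked}
At most $6V$ classes satisfy $n(\gamma)=0$.
\end{proposition}

\begin{proof}
Suppose that $n(\gamma)=0$, and let $t_0$ be a step taken by the axis. Since $p_{t_0}$ tends to $0$ at one end of $I_{t_0}$, there is a compact arc $X\subset I_{t_0}$ from $\gamma_-$ to a point at which $t_0$ is marked.

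We claim that only finitely many steps $t\ge t_0$ on the axis are marked somewhere on $X$. These steps have the form $\gamma^jt'$, where $j\ge0$ and $t_0\le t'<\gamma t_0$, and we have $p_{\gamma^jt'}(x)=p_{t'}(\gamma^{-j}x)$. Only finitely many $t'$ are marked somewhere on $X$, and none is marked at $\gamma_-$. The arcs $\gamma^{-j}X\subset X$ shrink to $\gamma_-$, so the claim follows.

There is therefore a first point $x_1$ of $X$ at which some step $t\ge t_0$ on the axis has $p_t(x_1)=u$. At this point, every step $t'>t$ on the axis has $p_{t'}(x_1)\ge u>\frac12$.

We now show that $(t,x_1)$ determines $\gamma_+$. Let $y\ne y'$ be points of $J_t$ which are not vertices. There is a last leaf separating $I_t$ from both of them. It is not a lift of $\delta$, since these lifts are limits of leaves from both sides. So it is the entrance to a triangle which the geodesics $(x_1,y)$ and $(x_1,y')$ leave through different exits. The two probabilities add up to $1$, so they cannot both exceed $\frac12$.

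Since $\gamma_+$ determines the primitive element $\gamma$, the classes with $n(\gamma)=0$ inject into $\mathcal B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{margulis}]
Suppose that $\La(\rho(\gamma))\le\log\frac32$. By \eqref{cost}, either $[\gamma]=[\delta^{\pm1}]$ or $n(\gamma)=0$. So there are at most $6V+2\le24m_k(\rho)$ such classes, by Lemma \ref{variation}. Summing over $k$ gives at most $24M\le80\,d^3|\chi(S)|$.
\end{proof}

\subsection{Closed geodesics with marked steps}\label{markedsec}

If $n(\gamma)\ge1$, let $s$ be a step on the axis which is marked at $x=\gamma_-$, and let $s'=\gamma s$. Then $s'$ is also marked at $x$, and $P_x(s,s')=e^{-\La(\rho(\gamma))}$. The class $[\gamma]$ gives rise in this way to $n(\gamma)$ orbits of pairs $(s,s')$. Each of these orbits determines $[\gamma]$, because $\Gamma$ acts freely on steps.

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
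Let $\varepsilon=e^{-T}$. We count the orbits of pairs $s<s'$ which are both marked at some point $x$ with $P_x(s,s')\ge\varepsilon$. Move $x$ towards the pivot of $s$, where $p_s$ tends to $1$, and stop at the first point $x_1$ at which one of the equalities
$$p_s(x_1)=u,\qquad p_{s'}(x_1)=u,\qquad P_{x_1}(s,s')=\varepsilon/2$$
holds. On $[x,x_1]$, both steps are marked and $P(s,s')\ge\varepsilon/2$.

In the first case, $(s,x_1)$ represents an element of $\mathcal B$. By Lemma \ref{sums}(3), each element accounts for at most $6/\varepsilon$ pairs. In the second case, $(s',x_1)$ represents an element of $\mathcal B$, and Lemma \ref{sums}(1) gives the same bound. So these two cases account for at most $72V/\varepsilon$ orbits.

In the third case, $P(s,s')$ has variation at least $\varepsilon/2$ on the set where both steps are marked and $\varepsilon/2\le P(s,s')\le\varepsilon$. By Lemma \ref{sums}(2), with $r=\varepsilon/2$ and $r=3\varepsilon/4$, for given $s$ and $x$ the steps $s'$ in question lie in two antichains. Proposition \ref{key} bounds the sum of these variations by $6V$. So the third case accounts for at most $12V/\varepsilon$ orbits.

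Adding the classes of Proposition \ref{unmarked} and $[\delta^{\pm1}]$, we find that
$$N_k(\rho,T)\le84Ve^T+6V+2\le360\,m_k(\rho)\,e^T.$$
We sum over $k$ and note that $360M\le1200\,d^3|\chi(S)|$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{mertens}]
We claim that, for every $n\ge1$,
\begin{equation}\label{nmarks}
n\sum_{n(\gamma)=n}e^{-\La(\rho(\gamma))}\le51V.
\end{equation}
It is enough to treat a finite set of classes. The left hand side is then the sum of $P_x(s,s')$ over the corresponding orbits of pairs, with $x=\gamma_-$. For each pair, $s'$ belongs to the antichain $\mathcal F(s,x)$ of steps which are the $n^{\rm th}$ step marked at $x$ on some geodesic continuing from $s$.

Move $x$ towards the pivot of $s$, up to the first point $x_1$ at which $p_t(x_1)=u$ for some $t$ with $s\le t\le s'$. By the choice of $u$, we have $x_1\ne x$. The marks from $s$ to $s'$ do not change on $[x,x_1)$. We choose $x_2\in[x,x_1)$ close to $x_1$. As there are finitely many pairs, we can do so in such a way that $(t,x_2)$ lies in one of at most $2\#\mathcal B$ orbits, one for each side of each point of $\mathcal B$. Then
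$$P_x(s,s')\le P_{x_2}(s,s')+\int_{[x,x_2]}|dP(s,s')|.$$
By Proposition \ref{key}, the integrals add up to at most $3V$. For given $(t,x_2)$, the first terms add up to at most
$$\sum_{\substack{s\le t\\ \text{marked at }x_2}}P_{x_2}(s,t)\sum_{\substack{s'\in\mathcal F(s,x_2)\\ s'\ge t}}P_{x_2}(t,s')\le4,$$
by \eqref{antichain} and Lemma \ref{sums}(1). The total is at most $3V+8\#\mathcal B\le51V$, which proves \eqref{nmarks}.

By \eqref{cost}, a class of length at most $T$ has $n(\gamma)\le5T/2$. So the sum in Theorem \ref{mertens} is at most
$$6V+2+51V\sum_{n\le5T/2}\frac1n\le228\,m_k(\rho)\log(e+7T).$$
Finally, $228M\le800\,d^3|\chi(S)|$.
\end{proof}

\section{The lower bound}

In this section, \emph{uniform} means depending only on $d$ and $g$. In Section \ref{rectangle} we find a rectangle of uniform mass on which most probabilities have bounded distortion. In Section \ref{recurrence} we show that the flow returns to it at a uniform rate. In Section \ref{schnirelmann} we concatenate returns to produce closed geodesics at every scale.

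\subsection{A rectangle with bounded distortion}\label{rectangle}

Fix a step $s_0$, and write $J=J_{s_0}$ and $\mu(X)=\omega(X\times J)$. By Lemma \ref{variation}, $d\mu=p_{s_0}\,dh_{s_0}\ge\frac12dp_{s_0}$. Starting from the end of $I_{s_0}$ at which $p_{s_0}$ vanishes, consider the arc up to the first point where $p_{s_0}=\frac12$. It has $\mu$-mass at least $\frac14$. So there is a compact arc $Z\subset I_{s_0}$ with
$$\mu(Z)=\tfrac18\qquad\text{and}\qquad p_{s_0}\le\tfrac12\ \text{ on }Z.$$
In particular, $s_0$ is marked at every point of $Z$.

Let $N=\lceil96M\rceil$, so that $N\ge24V$. Cut $Z$ into $N$ arcs of equal $\mu$-mass. We claim that one of these arcs, say $W$, satisfies
\begin{equation}\label{goodarc}
\sum_{s\in\mathcal F}\Var_WP(s_0,s)\le\tfrac18
\end{equation}
for every antichain $\mathcal F$ of steps $s>s_0$. If not, choose on each arc an antichain which violates \eqref{goodarc}, and apply Proposition \ref{key} to this family and its translates. This gives $N/8<3V$, a contradiction.

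Call a step $s>s_0$ \emph{bad} if $\max_WP(s_0,s)>2\min_WP(s_0,s)$. In that case $\max_WP(s_0,s)\le2\Var_WP(s_0,s)$. Let $Y$ be the set of points of $J$ which lie in no $J_s$ with $s$ bad. The union of the arcs of finitely many bad steps is the union over an antichain. So \eqref{goodarc} gives
\begin{equation}\label{Y}
\nu_x(Y)\ge\tfrac34\,\nu_x(J)\qquad\text{for all }x\in W.
\end{equation}

If $\gamma s_0\ge s_0$, we set $\uP(\gamma)=\min_{x\in W}P_x(s_0,\gamma s_0)$. We will work with the monoid
$$\mathcal S=\{\gamma\in\Gamma\mid\gamma s_0\ge s_0\ \text{ and }\ W\subset\gamma W\}.$$
Since $P_x(s_0,\gamma\beta s_0)=P_x(s_0,\gamma s_0)\,P_{\gamma^{-1}x}(s_0,\beta s_0)$, we have
\begin{equation}\label{super}
\uP(\gamma\beta)\ge\uP(\gamma)\,\uP(\beta)\qquad\text{for }\gamma,\beta\in\mathcal S.
\end{equation}

\subsection{Recurrence}\label{recurrence}

\begin{lemma}\label{returns}
Let $\kappa=1/(64NM)$. For every $T>0$, the sum of $\uP(\gamma)$ over the elements $\gamma\in\mathcal S$ with $\uP(\gamma)\ge e^{-T}/4$ is at least $\kappa T-3$.
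\end{lemma}

\begin{proof}
We work in $\mathsf L_\rho^{\alpha_k}/\Gamma$ with the invariant measure $\vol=\omega\otimes d\tau$, whose total mass is at most $M$. Since $p_{s_0}\le\frac12$ on $W$, the set
$$B=\{(x,y,\nu)\mid x\in W,\ y\in Y\cap\operatorname{int}J,\ \tfrac12<\nu(J)\le1\}$$
is contained in $B_{s_0}$. So it embeds in the quotient, up to a null set. By \eqref{Y}, $\vol(B)\ge\frac34\mu(W)\log2$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\frac{T^2\vol(B)^2}{M}\le\Big\|\int_0^T1_B\circ\phi_\tau\,d\tau\Big\|_{L^2}^2\le2T\int_0^T\vol(B\cap\phi_{-\tau}B)\,d\tau.
\end{equation}

Suppose that $(x,y,\nu)\in B$ flows into $\gamma B$ at a time $\tau\in[0,T]$. Then $\gamma s_0\ge s_0$, $x\in W\cap\gamma W$ and $P_x(s_0,\gamma s_0)\ge e^{-T}/2$. Since $y\in Y\cap\gamma J$, the step $\gamma s_0$ is not bad. Hence $\uP(\gamma)\ge e^{-T}/4$ and $\omega(W\times\gamma J)\le2\uP(\gamma)\mu(W)$. Let $\mathcal R$ be the set of elements $\gamma$ which arise in this way. An orbit spends time $\log2$ in each translate of $B$ that it meets, so
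$$\int_0^T\vol(B\cap\phi_{-\tau}B)\,d\tau\le2(\log2)^2\mu(W)\sum_{\gamma\in\mathcal R}\uP(\gamma).$$
Comparing with \eqref{CS}, and using $\mu(W)=1/(8N)$, we get $\sum_{\mathcal R}\uP(\gamma)\ge\kappa T$.

If $\gamma\in\mathcal R\setminus\mathcal S$, then $W$ meets $\gamma W$ without being contained in it. So $\gamma z\in W$ for an endpoint $z$ of $W$. The step $\gamma^{-1}s_0<s_0$ is then marked at $z$, and
$$\uP(\gamma)\le P_{\gamma z}(s_0,\gamma s_0)=P_z(\gamma^{-1}s_0,s_0).$$
By Lemma \ref{sums}(1), each of the two endpoints contributes at most $\frac32$ to the sum.
\end{proof}

\subsection{Closed geodesics at every scale}\label{schnirelmann}

We call a subset of $\mathcal S$ an antichain if the corresponding steps $\gamma s_0$ form one. Let $A_n$ be the largest size of an antichain in $\{\gamma\in\mathcal S\mid\uP(\gamma)\ge2^{-n}\}$.

\begin{proposition}\label{growth}
There is a uniform constant $c_1>0$ such that $A_n\ge c_12^n$ for all $n\ge1$.
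\end{proposition}

\begin{proof}
Let $a_n=2^{-n}A_n$. Then $2^{-n}\le a_n\le1$, by considering the identity and by \eqref{antichain}. If $\mathcal F$ and $\mathcal F'$ are antichains in $\mathcal S$, then the arcs $\gamma\beta J$, for $(\gamma,\beta)\in\mathcal F\times\mathcal F'$, have disjoint interiors. So \eqref{super} gives
$$a_{n+n'}\ge a_na_{n'}.$$

If $\gamma,\beta\in\mathcal S$ and $\gamma s_0<\beta s_0$, then $\uP(\beta)\le\frac12\uP(\gamma)$, because $p_{\beta s_0}\le\frac12$ on $W\subset\beta W$. So the elements of $\mathcal S$ with $2^{-j}\le\uP<2^{-j+1}$ form an antichain, and the sum of $\uP$ over them is at most $2a_j$. For $j=0$ the only such element is the identity. Lemma \ref{returns}, with $T=(n-2)\log2$, now gives
$$2\sum_{j=1}^na_j\ge\kappa(n-2)\log2-4.$$
Hence there is a uniform $n_0$ such that $\sum_{j=1}^na_j\ge\kappa n/4$ for all $n\ge n_0$. Since $a_j\le1$, at least $\kappa n/8$ of the indices $j\le n$ then satisfy $a_j\ge\kappa/8$.

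Let $c_0=\min\{\kappa/8,2^{-n_0}\}$ and $G=\{j\ge1\mid a_j\ge c_0\}$. The set $G$ contains $1,\ldots,n_0$, so $\#(G\cap[1,n])\ge\kappa n/8$ for every $n\ge1$. By Schnirelmann's theorem \cite[Chapter 7]{nathanson}, there is an integer $q$, depending only on $\kappa$, such that every positive integer is a sum of at most $q$ elements of $G$. Therefore $a_n\ge c_0^{\,q}$ for all $n$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{main} and \ref{mertens}]
Take an antichain in $\mathcal S$ with at least $c_12^n$ elements, all satisfying $\uP\ge2^{-n}$. At most one of them fixes the pivot of $s_0$, since the arcs $\gamma J$ of such elements are nested. We discard it.

Let $\gamma$ be one of the remaining elements. Since $\gamma^{-1}W\subset W$ and $\gamma J\subset J$, we have $\gamma_-\in W$ and $\gamma_+\in J$. The axis of $\gamma$ is not a leaf, for otherwise it could not cross the entrance of $s_0$, and $\gamma_+$ would be the pivot. So the axis takes the step $s_0$, and \eqref{closed} gives $\La(\rho(\gamma))\le n\log2$.

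Each conjugate $\beta^{-1}\gamma\beta$ in the antichain gives a step $\beta s_0$ on the axis of $\gamma$ with $p_{\beta s_0}(\gamma_-)\le\frac12$. Different conjugates give steps which are different modulo $\langle\gamma\rangle$. By Lemma \ref{product}, there are at most $n$ of them. We have therefore found at least $(c_12^n-1)/n$ conjugacy classes of length at most $n\log2$.

The primitive root of each of these classes has length at least $\log2$. So those which are not primitive are $j^{\rm th}$ powers, with $2\le j\le n$, of primitive classes of length at most $\frac n2\log2$. By the upper bound in Theorem \ref{main}, there are at most $360Mn2^{n/2}$ of them. Thus
$$N_k(\rho,n\log2)\ge\frac{c_12^n-1}{n}-360Mn2^{n/2}.$$
Taking $n=\lfloor T/\log2\rfloor$ gives the lower bound in Theorem \ref{main}, with uniform $c$ and $T_0$.

By partial summation, the sum in Theorem \ref{mertens} is at least $\int_{T_0}^TN_k(\rho,\tau)e^{-\tau}d\tau$, which is at least $c\log(T/T_0)$.
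\end{proof}

\section{Consequences and an example}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{compact}]
We have $n\le N_k(\rho,\ell_n^k(\rho))$, so the upper bound in Theorem \ref{main} gives the first inequality. If $A$ is large enough in terms of $c$ and $T_0$, then $T=\log n+\log\log(n+2)+A$ satisfies $T\ge T_0$ and $ce^T/T\ge n$ for all $n\geq 1$. This gives the second inequality. A diagonal argument produces the subsequence, and both inequalities pass to the limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{other}]
If $L(\rho(\gamma))\le T$, then $\La(\rho(\gamma))\le T/a$ for some $k$. We apply Theorem \ref{main}.
\end{proof}

\subsection{Short curves which fill}\label{example}

The exceptional classes in Theorem \ref{margulis} need not resemble a multicurve. Consider the group generated by the reflections in the sides of a hyperbolic triangle with all angles $\pi/4$. For $w>0$, let it act on $\R^3$ by $r_i(e_j)=e_j-C_{ij}e_i$, where
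$$C=\begin{pmatrix}2&-\sqrt2\,w&-\sqrt2\\-\sqrt2/w&2&-\sqrt2\\-\sqrt2&-\sqrt2&2\end{pmatrix}.$$
Let $\Gamma$ be a torsion-free, orientation-preserving subgroup of finite index, and let $\rho_w$ be the restriction to $\Gamma$. Since $\rho_1$ is $3$-Fuchsian, every $\rho_w$ is Hitchin.

The characteristic polynomial of $r_1r_2r_3$ is
$$\lambda^3-(3+2\sqrt2\,w)\lambda^2-(3+2\sqrt2/w)\lambda+1.$$
As $w\to\infty$, its two smaller roots are asymptotic to $\pm(2\sqrt2\,w)^{-1/2}$. So $L_{\alpha_1}((r_1r_2r_3)^{-1})\to0$. The axes of the conjugates of $r_1r_2r_3$ join the midpoints of the sides of the triangles, and they cut $\mathbb H^2$ into compact polygons. They project to a finite collection of closed geodesics which fills $S$. With suitable orientations, all of these geodesics have $L_{\alpha_1}$-length tending to zero as $w\to\infty$.

\end{document}
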